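\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\card}{\operatorname{card}}

\begin{document}
\title[Multi-degree bounds on triangulations]{Multi-degree bounds on triangulations of real varieties and semi-algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a variety in $\R^k$ is defined by polynomials of degree at most $d_i$ in the $i$-th variable, its Betti numbers are at most $d_1\cdots d_k$ times a function of $k$. We prove a bound of the same order for the number of simplices in a triangulation. It applies to non-singular varieties of any codimension, and to the sets cut out on them by transverse inequalities. The additional factor is polylogarithmic in the degrees and in the condition number, and singly exponential in $k$. Earlier general bounds are either doubly exponential in $k$ or polynomial in the condition number. The main tool is a global form of the Yomdin--Gromov parametrization: one embedding of the cube, with bounded geometry and nearly optimal volume, on which given rational functions become uniformly analytic.
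\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout the paper $k\ge 2$, and logarithms are to base $2$. A \emph{triangulation} of a compact semi-algebraic set is a semi-algebraic homeomorphism onto it from a finite simplicial complex. Its \emph{size} is the number of simplices.

\subsection{Background}
By the theorems of Ole{\u\i}nik--Petrovski{\u\i} \cite{OP}, Thom \cite{T} and Milnor \cite{M}, the homology of a real variety is no larger than a B\'ezout number. Basu and Rizzie \cite{BR} refined this principle by letting different variables, and different polynomials, have different degrees. It is natural to ask whether the B\'ezout number controls the whole topology of the set, that is, the size of a triangulation. Such a bound also controls the torsion in homology and the length of a presentation of the fundamental group.

Counting critical points does not answer this question. It bounds the number of cells in a handle decomposition, but says nothing about how the cells are attached. Basu and Karisani \cite{BK} point out that even a bound singly exponential in $k$ is not known.

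We give a positive answer for non-singular sets, up to a factor polylogarithmic in the degrees and the condition number. We do not remove the dependence on the condition number. For singular sets we obtain the bound only after an arbitrarily small thickening.

\subsection{Prior results}

\subsubsection{Basic notation and definitions}
\begin{notation}
Let $I_r=[-r,r]^k$. Fix positive integers $d_1,\dots,d_k$, and let $d$ be the largest of them. A polynomial $P\in\R[X_1,\dots,X_k]$ is \emph{normalized} if $\deg_{X_i}P\le d_i$ for all $i$, and $|P|\le1$ on $I_3$. A \emph{box} is a closed $k$-dimensional cell of the grid $\prod_i d_i^{-1}\mathbb Z$. We write $N(S)$ for the number of boxes meeting $S$. Thus $N(S)\le4^kd_1\cdots d_k$ if $S\subset I_1$.

Vectors and matrices carry the Euclidean norm of their entries, and $\D$ is the open unit disc in $\C$. Covectors $\xi_1,\dots,\xi_j$ are \emph{$\eta$-independent} if $|\sum c_i\xi_i|\ge\eta|c|$ for all $c\in\R^j$. All implied constants are absolute.
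\end{notation}

\begin{definition}
Let $\cQ,\cP$ be finite families of normalized polynomials, let $V=\mathrm{Zer}(\cQ,\R^k)$, and let $\kappa\ge4$. The pair $(\cQ,\cP)$ is \emph{$\kappa$-regular} if $V$ is a smooth submanifold near $I_3$, and the following hold at each $x\in V\cap I_3$.
\begin{enumerate}
\item $|d\cQ(x)v|\ge|v|/\kappa$ for every $v$ normal to $V$.
\item The differentials on $T_xV$ of those $P\in\cP$ with $|P(x)|\le1/\kappa$ are $1/\kappa$-independent.
\end{enumerate}
A \emph{stratum} is a connected component of the realization on $V$ of a sign condition on $\cP$.
\end{definition}

The family $\cQ$ may be empty, and $V$ need not be a complete intersection.

\subsubsection{General bounds}
The multi-degree bound of \cite{BR} shows that the Betti numbers of $V$ sum to at most $k^{O(k)}d_1\cdots d_k$. For triangulations, cylindrical decomposition gives size $(sd)^{2^{O(k)}}$ for $s$ polynomials of total degree $d$ \cite[Chapter 5]{BPR}. Kerber and Sagraloff \cite{KS} obtained tight bounds for plane curves and improvements in higher dimensions. The complexes constructed in \cite{BK} have size $(sd)^{k^{O(\ell)}}$, and they capture the homotopy type up to dimension $\ell$.

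\subsubsection{Bounds depending on a condition number}
Whitney's method \cite{W,BKW} triangulates a submanifold with a number of simplices polynomial in the inverse of its reach. B\"urgisser, Cucker and Lairez \cite{BCL} compute the homology of basic semi-algebraic sets at a cost polynomial in a condition number. For integer input both quantities can be doubly exponential in $k$, so these bounds do not improve the worst case.

\subsubsection{Parametrizations}
The Yomdin--Gromov lemma \cite{G} covers a bounded semi-algebraic set by charts with bounded derivatives. Analytic versions, in which the number of charts is polylogarithmic in the precision, appear in \cite{FY,CFY,BN}. These results do not give the uniformly bounded transition maps that we need in order to triangulate, nor a singly exponential dependence on $k$.

\medskip
We state our results in \S\ref{sec:main} and collect the tools in \S\ref{sec:prelim}. The proofs occupy \S\ref{sec:proofs}. Two applications are given in \S\ref{sec:app}, and open problems in \S\ref{sec:open}.

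\section{Main results}\label{sec:main}

\subsection{Triangulations of non-singular sets}
\begin{theorem}\label{thm:main}
Let $(\cQ,\cP)$ be a $\kappa$-regular pair with $s\ge1$ polynomials in all, and let $S\subset I_1$ be a compact union of strata. Then $S$ has a triangulation, compatible with the strata, of size at most
\[
N(S)\,\bigl(s\log(\kappa d)\bigr)^{k^{O(1)}}.
\]
In particular, the size is at most $d_1\cdots d_k\,(s\log(\kappa d))^{k^{O(1)}}$.
\end{theorem}

\begin{remark}
The factor $d_1\cdots d_k$ is necessary. Let $T_a$ be the Chebyshev polynomial of degree $a$, and put $P=\frac1k\bigl(\sum_iT_{\lfloor d_i/2\rfloor}(X_i/3)^2-\frac14\bigr)$. For large $d_i$, the pair $(\emptyset,\{P\})$ is $k^{O(1)}$-regular, and $\{P\le0\}$ has at least $2^{-O(k)}d_1\cdots d_k$ components inside $I_1$.
\end{remark}

\subsection{Singular sets}
\begin{theorem}\label{thm:sing}
Let $S\subset I_1$ be obtained by unions and intersections from the sets $\{x\in I_1: P(x)\le0\}$, where $P$ ranges over $s$ arbitrary normalized polynomials. For $0<\eps\le1/4$, let $S^\eps$ be obtained in the same way from the sets $\{x\in I_2:P(x)\le\eps\}$. Then some compact semi-algebraic set $S'$ with $S\subset S'\subset S^\eps$ has a triangulation of size at most $N(S)(s\log(d/\eps))^{k^{O(1)}}$.
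\end{theorem}

\subsection{An embedding with bounded geometry}
Both theorems rest on the following result, which needs no regularity hypothesis.

\begin{theorem}\label{thm:embed}
Let $0<\eps\le1/4$. Let $f_1,\dots,f_s$ be quotients of normalized polynomials, such that on $I_2$ the denominators are at least $\eps$ and $|f_j|\le1$. There is a semi-algebraic, real analytic embedding $\Phi:I_2\to\R^M$ with the following properties.
\begin{enumerate}
\item For each $p\in I_2$, let $u$ be the orthogonal projection of $\Phi-\Phi(p)$ to the tangent space at $\Phi(p)$, written in a suitable orthonormal basis. Then $x$, $\Phi$ and the $f_j$ extend to holomorphic functions of $u\in\D^k$.
\item On this chart $|\Phi-\Phi(p)|\le2k$, and each of the functions $d_ix_i$ and $f_j$ stays within $(10k)^{-10}$ of its value at $p$.
\item The image of each box in $I_2$ has $k$-dimensional volume at most $(s\log(d/\eps))^{k^{O(1)}}$.
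\end{enumerate}
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Real algebraic preliminaries}
We use quantifier elimination in the following form \cite[Theorem 14.16]{BPR}. Consider a formula with $O(k)$ variables, a bounded number of quantifier blocks, and $s$ polynomials of degree at most $n$, where $n\ge2$. It is equivalent to a quantifier-free formula in $(sn)^{k^{O(1)}}$ polynomials of degree $n^{k^{O(1)}}$. Integer input of bit size $\tau$ gives output of bit size $\tau n^{k^{O(1)}}$. In particular, the set defined has at most $(sn)^{k^{O(1)}}$ components.

We also use two classical inequalities for a univariate polynomial $A$ of degree $n$ with $|A|\le1$ on $[-3,3]$. Markov's inequality gives $|A'|\le n^2$ on that interval. The Bernstein--Walsh inequality gives $|A(x+z)|\le2^{O(n|z|)}$ for $x\in[-2,2]$ and $z\in\C$.

The next lemma is a special case of the semi-algebraic version of Thom's first isotopy lemma \cite[\S II.6]{Sh}.

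\begin{lemma}\label{lem:isotopy}
Let $X\subset\R^k\times[0,1]$ be a compact semi-algebraic set, partitioned into finitely many semi-algebraic pieces. Suppose that the pieces are locally given by sign conditions on semi-algebraic $C^2$ functions, and that the functions vanishing at any point of $X$ have independent differentials in $x$. Then the fibers $X_0$ and $X_1$ are semi-algebraically homeomorphic, compatibly with the partition.
\end{lemma}

\subsection{Analytic preliminaries}
Cauchy's estimates and the contraction principle give the following.

\begin{lemma}\label{lem:ift}
There is a constant $C$ with the following property. Let $A\ge2$, and let $F(z,a)$ be a holomorphic map between Banach spaces, bounded by $A$ on the ball of radius $1/A$ about $(z_0,a_0)$. Suppose that $\|F_z^{-1}\|\le A$ and $\|F\|\le A^{-C}$ at $(z_0,a_0)$. Then, for $\|a-a_0\|\le A^{-C}$, the equation $F=0$ has a unique solution $z(a)$ within $A^{-C/2}$ of $z_0$. It is holomorphic in $a$, it satisfies $\|z(a)-z_0\|\le2A\|F(z_0,a)\|$, and $\|F_z^{-1}\|\le2A$ along it.
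\end{lemma}

We need Yomdin's quantitative Sard theorem \cite{Y} with explicit dependence on the dimension. The proof follows his idea.

\begin{lemma}\label{lem:sard}
Let $j\le2k+1$ and $0<\eta\le1/4$. Let $h:\D^k\to\C^j$ be holomorphic, real on real points, and bounded by $2^{O(k)}$. Consider the $c\in\R^j$ for which there is $u\in[-\frac12,\frac12]^k$ such that $|h(u)-c|\le\eta$ and the components of $dh(u)$ are not $\eta$-independent. They form a set of measure at most $\eta(\log1/\eta)^{k^{O(1)}}$.
\end{lemma}

\begin{proof}
A Taylor polynomial $h'$ of degree $n=O(k+\log1/\eta)$ is $\eta$-close to $h$ in $C^1$ on the cube. Let $\Sigma$ be the compact set of $(u,v)\in[-\frac12,\frac12]^k\times[-1,1]^j$ such that $|\lambda\cdot dh'(u)|\le2\eta$ for some unit vector $\lambda$. The set in question lies in the image of $\Sigma$ under $\tilde h=h'(u)+2\eta v$.

Let $\Gamma$ consist of the lexicographically least point of each fiber of $\tilde h|_\Sigma$. Then $\dim\Gamma\le j$. By quantifier elimination, almost every fiber of a coordinate projection $\Gamma\to\R^j$ has at most $n^{k^{O(1)}}$ points. Hence $\Gamma$ has $j$-dimensional volume at most $n^{k^{O(1)}}$. The Jacobian of $\tilde h|_\Gamma$ is at most $2^{O(k^2)}\eta$, and the area formula finishes the proof.
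\end{proof}

Finally, we recall the Lov\'asz local lemma \cite{EL}. Suppose that finitely many events each have probability at most $\pi$, and that each is independent of the collection of all but at most $\Delta$ of the others. If $4\pi\Delta\le1$ and $\Delta\ge1$, then with positive probability none of them occurs.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Summary of the methods}
We build $\Phi$ in $k$ steps. After $m$ steps, the slices on which $x_{m+1},\dots,x_k$ are constant have charts of unit size. The next step measures how far these charts can be continued in the variable $x_{m+1}$. It then adds to $\Phi$ the Taylor coefficients of the charts at that scale. This resembles a Nash blow-up, performed one direction at a time.

The key point is that, at precision $2^{-\Lambda}$, the first $O(\Lambda)$ coefficients already determine how far a chart can be continued. No variable is ever eliminated. So each step multiplies $\Lambda$ by a constant and the degrees by $\Lambda^{O(1)}$, whereas a step of cylindrical decomposition squares the degrees.

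The volume is estimated by Taylor approximation on each box, as in the coarse B\'ezout theorem of \cite{BP}. We then make the equations transverse in the new metric by local perturbations, in the spirit of Donaldson \cite{Do}. Finally we cut the set into polytopes by a weighted Voronoi diagram. The choice of weights adapts the sliver exudation of \cite{CD}.

\subsection{Models}
Fix a large constant $C_0$. Write $z=(x,y)\in\C^k\times\C^n$.

\begin{definition}
Let $\Lambda\ge\max(C_0k^2,\log d)$ be an integer. A \emph{model of rank $m$ and height $\Lambda$} consists of:
\begin{enumerate}
\item a real polynomial map $E:\C^k\times\C^n\to\C^n$ of degree at most $4$, with $n$ and all coefficients bounded by $2^\Lambda$;
\item a continuous map $y:I_2\to\R^n$ with $E(x,y(x))=0$;
\item among the coordinates of $y$, a vector $\Phi$ and a matrix $\ell$ with $m$ rows.
\end{enumerate}
Call a zero of $E$ \emph{good} if $|z|\le2^\Lambda$ and $|E_y^{-1}|\le2^\Lambda$ there. We require, for every $p\in I_2$, a holomorphic map $z_p$ from $\D^m$ to the good zeros, with $z_p(0)=(p,y(p))$, along which
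\begin{equation}\label{eq:chart}
x_i=p_i\ \ (i>m),\qquad \ell(p)(\Phi-\Phi(p))=u,\qquad |\Phi-\Phi(p)|\le2k,\qquad|\ell|\le2k.
\end{equation}
We also require the rows of $\ell(p)$ to be an orthonormal basis of the image of $\partial_u\Phi$ at $u=0$.
\end{definition}

Good zeros are simple in $y$. So for real $u$, the point $z_p(u)$ stays on the graph of $y$ as long as its $x$-coordinate stays in $I_2$.

\begin{definition}
The \emph{oscillation} of a model is the largest diameter of the image of a box under $\Phi$. The model has \emph{complexity} $D\ge\Lambda$ if there are a subvector $\zeta$ of $y$ of length at most $2k^2m$, polynomials $A_0,A_1,\dots$ in $(x,\zeta)$, and a polynomial system $H(x,\zeta)$ with one equation for each coordinate of $\zeta$, such that the following hold.
\begin{enumerate}
\item On the graph of $y$ we have $H=0$, $|A_0|\ge2^{-D}$ and $|\det H_\zeta|\ge2^{-D}$. Each coordinate of $y$, and each entry of $E_y^{-1}$, equals some $A_\nu/A_0$ there.
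\item Each of these polynomials has degree at most $D$ in $\zeta$ and at most $Dd_i$ in $x_i$. The sup norms on $I_3$ of its coefficients with respect to $\zeta$ sum to at most $2^D$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:step}
Suppose given a model of rank $m<k$, height $\Lambda$, complexity $D$ and oscillation $\Omega$. Then there is a model of rank $m+1$, height $O(\Lambda)$, complexity $D\Lambda^{O(1)}$, and oscillation at most $(\Omega+1)\Lambda^{O(k)}$. Its vector $\Phi^+$ contains $\lambda\Phi$ as a subvector, for some $\lambda\ge1$.
\end{proposition}

\begin{proof}
Put
\[
J=C_1\Lambda,\qquad K=C_2\Lambda^2,\qquad R=(K+1)^k,\qquad\omega_l=16^{\min(l,J)}.
\]
The integers $C_1,C_2$ are chosen below, in this order. We then take $C_0$ so large that $R\le2^\Lambda$. On the zeros of $E$ where $B=E_y^{-1}$ exists, consider the vector function
\[
w=(\Phi,\ \ell,\ x_{m+1},\ 2^{-\Lambda}z,\ 2^{-\Lambda}B).
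\]
For $p\in I_2$, let
\[
F^p(z;u,t)=\bigl(E(z),\ \ell(p)(\Phi-\Phi(p))-u,\ x_{m+1}-p_{m+1}-t,\ (x_i-p_i)_{i>m+1}\bigr).
\]

\smallskip\noindent\emph{Step 1: a short continuation.}
Suppose that matrices $B,Y$ satisfy
\begin{equation}\label{eq:inverse}
E_y(z)B=I,\qquad F^p_z(z)Y=(0,I,0,0).
\end{equation}
Multiply $F^p_z$ on the right by the matrix whose column blocks are $(0,B)$, $Y$, and the unit vectors in the directions $x_i$, $i>m$. After reordering the three blocks, the product is block triangular with identity diagonal. So $(F^p_z)^{-1}$ is a polynomial of bounded degree in $z,B,Y,\ell(p)$, and it is bounded by $2^{O(\Lambda)}$ if these are. This bound persists if \eqref{eq:inverse} holds only up to a sufficiently small error $2^{-O(\Lambda)}$.

Along $z_p$ we may take $Y=\partial_uz_p$. By Lemma \ref{lem:ift}, there is a constant $c$ such that $z_p$ extends to a solution $z_p(u,t)$ of $F^p=0$ on $|u_i|\le\frac12$, $|t|\le2^{-c\Lambda}$. On this set $|w-w(p)|\le10k$. Writing $w=\sum w_{\alpha l}u^\alpha t^l$, we get
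\begin{equation}\label{eq:c1}
|w_{\alpha l}|\le10k\,2^{|\alpha|}\,2^{c\Lambda l}\qquad\text{for }(\alpha,l)\ne0.
\end{equation}

Define $\sigma=\sigma(p)>0$ by
\begin{equation}\label{eq:sigma}
\sum_{|\alpha|\le K,\ 1\le l\le K}\bigl|\omega_l\,8^{-|\alpha|}\sigma^lw_{\alpha l}\bigr|^2=1.
\end{equation}
The left side increases with $\sigma$, so $\sigma$ is unique and continuous in $p$. The component $x_{m+1}$ of $w$ shows that $\sigma\le1/16$, and \eqref{eq:c1} shows that $\sigma\ge2^{-O(\Lambda)}$.

\smallskip\noindent\emph{Step 2: continuation to radius $4\sigma$.}
Let $\bar w,\bar z,\bar B$ be the Taylor polynomials of degree $J$ in $t$, whose coefficients are functions of $u$. We estimate them on $|u_i|\le\frac18$, $|t|\le16\sigma$.

By \eqref{eq:sigma} and Cauchy--Schwarz, the terms of $\bar w$ with $l\ge1$ and $|\alpha|\le K$ sum to at most $\sqrt R$. By \eqref{eq:c1}, the terms with $|\alpha|>K$ sum to at most $1$, provided that $K\ge C\Lambda J$ for a large constant $C$. The terms with $l=0$ are controlled by \eqref{eq:chart}. The same argument applies to $\partial_u\bar w$. Thus $\bar w-w(p)$ and $\partial_u\bar w$ are bounded by $R^{O(1)}$. It follows that $\bar z,\bar B,\partial_u\bar z$ are bounded by $2^{O(\Lambda)}$, with a constant independent of $C_1$ and $C_2$.

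The three functions
\[
F^p(\bar z;u,t),\qquad E_y(\bar z)\bar B-I,\qquad F^p_z(\bar z)\partial_u\bar z-(0,I,0,0)
\]
are therefore bounded by $2^{O(\Lambda)}$, and they are divisible by $t^{J+1}$. By the Schwarz lemma they are at most $2^{O(\Lambda)}4^{-J}$ for $|t|\le4\sigma$. Take $C_1$ large. Then Step 1 bounds $F^p_z(\bar z)^{-1}$, and Lemma \ref{lem:ift} corrects $\bar z$ to an exact holomorphic solution on which $|w-\bar w|\le1$. This solution agrees with $z_p$ at $t=0$, so it continues $z_p$. Hence
\begin{equation}\label{eq:c2}
|w_{\alpha l}|\le R^{O(1)}\,8^{|\alpha|}(4\sigma)^{-l}\qquad\text{for }(\alpha,l)\ne0.
\end{equation}

Now rescale, putting $f(u,t)=w(z_p(u/8,\sigma t))$. Let $\theta=1/(c\Lambda+2)$. The geometric mean of \eqref{eq:c1} and \eqref{eq:c2}, with weights $\theta$ and $1-\theta$, gives
\[
|f_{\alpha l}|\le R^{O(1)}4^{-\theta|\alpha|}2^{-l}\qquad\text{for }(\alpha,l)\ne0.
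\]
We deduce that, for $C_2$ large,
\begin{equation}\label{eq:margin}
\sum_{(\alpha,l)\ne0}\omega_l\,|f_{\alpha l}|\,(1+1/K)^{|\alpha|+l}\le R^{O(1)}.
\end{equation}
Indeed, the terms with $|\alpha|,l\le K$ are controlled by \eqref{eq:sigma}, or by \eqref{eq:c1} when $l=0$. The remaining terms sum to at most $R^{O(1)}16^J2^{-\theta K/2}\le1$.

\smallskip\noindent\emph{Step 3: moving the center.}
The weights $\omega_l$ are non-decreasing and submultiplicative. So the power series $g$ with $\|g\|=\sum\omega_l|g_{\alpha l}|<\infty$ form a Banach algebra $\cA$. If $\|h_i\|\le1/K$ for all $i$, the binomial formula shows that substituting $(u,t)+h$ into $u^\alpha t^l$ gives a series of norm at most $\omega_l(1+1/K)^{|\alpha|+l}$. By \eqref{eq:margin}, the map
\[
h\longmapsto f((u,t)+h)-w(p)
\]
is therefore holomorphic, and bounded by $R^{O(1)}$, on the ball of radius $1/K$ in $\cA^{m+1}$.

For small $a=(a',a'')\in\C^m\times\C$, let $q=q(a)=z_p(a'/8,\sigma a'')$. Define $F^q$ by the same formula as $F^p$. Along the solution of $F^q(z;u/8,(1+\beta)\sigma t)=0$ through $q$, the function $w$ equals
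\[
f^{a,\beta}=f\bigl(u+h,\ a''+(1+\beta)t\bigr).
\]
Here $h\in\cA^m$ is determined by
\begin{equation}\label{eq:h}
h-a'+8\bigl(\ell(q)-\ell(p)\bigr)\bigl(f_\Phi(u+h,a''+(1+\beta)t)-\Phi(q)\bigr)=0,
\end{equation}
where $f_\Phi$ is the $\Phi$-component of $f$. At $a=0$ this equation reads $h=0$. Lemma \ref{lem:ift} solves it for $|a|,|\beta|\le R^{-O(1)}$.

Next impose \eqref{eq:sigma} on $f^{a,\beta}$, with squared norms replaced by sums of squares of components. At $a=0$, $\beta=0$, the derivative of the left side in $\beta$ is at least $2$. So Lemma \ref{lem:ift} determines $\beta=\beta(a)$. Put $f^a=f^{a,\beta(a)}$ and $\sigma(q)=(1+\beta)\sigma$. For real $q$ over $I_2$, uniqueness shows that these are the series and the scale attached to $q$ in Steps 1 and 2.

Define
\[
\Psi=(\omega_lf^a_{\alpha l})_{|\alpha|,\,l\le K},\qquad
\Theta=\Bigl(\Psi,\ \Bigl(\frac1{1+2^i\sigma(q)}\Bigr)_{0\le i\le C\Lambda}\Bigr),
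\]
where $C$ is such that $\sigma\ge2^{-C\Lambda}$ on $I_2$. Then $\Theta(a)-\Theta(0)$ is holomorphic and bounded by $R^{O(1)}$ for $|a|\le R^{-O(1)}$.

\smallskip\noindent\emph{Step 4: $\Theta$ is uniformly an immersion.}
Let a dot denote the derivative at $a=0$ in a real direction $\dot a$. We claim that
\begin{equation}\label{eq:imm}
|\dot a|\le R^{O(1)}|\dot\Theta|.
\end{equation}
Some $2^i\sigma$ lies in $[1,2]$, so $|\dot\beta|\le5|\dot\Theta|$. The constant term of $f^a$ contains $\Phi(q)$ and $\ell(q)$. Since $\dot a'=8\ell(p)\dot\Phi$, equation \eqref{eq:h} gives $|\dot a'|+\|\dot h\|\le R^{O(1)}|\dot\Theta|$. Moreover,
\[
\dot f=(\partial_uf)\,\dot h+\dot\beta\,t\,\partial_tf+\dot a''\,\partial_tf.
\]
Let $[g]$ be the Euclidean norm of $(\omega_lg_{\alpha l})_{|\alpha|,l\le K}$. Then $[g]\le\|g\|$ and $[\dot f]=|\dot\Psi|$. By \eqref{eq:margin}, the first derivatives of $f$ have norm at most $R^{O(1)}$. So $|\dot a''|\,[\partial_tf]\le R^{O(1)}|\dot\Theta|$. Finally, \eqref{eq:sigma} and $\omega_{l-1}\ge\omega_l/16$ give $[\partial_tf]\ge1/16$. This proves \eqref{eq:imm}.

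\smallskip\noindent\emph{Step 5: the new charts.}
Let $W(q)$ be the derivative of $\Theta$ at $q$ in the rescaled coordinates $(u,t)$ centered at $q$. It is the product of $\partial_a\Theta$ and the Jacobian matrix of $(u+h,a''+(1+\beta)t)$ at the origin. So it is holomorphic in $a$ and bounded by $R^{O(1)}$. By \eqref{eq:imm}, the same holds for $T=(W^tW)^{-1/2}$ on a ball of radius $R^{-O(1)}$. For a large constant $C_3$, put
\[
\ell^+=TW^t,\qquad\Phi^+=R^{C_3}\Theta.
\]
By Lemma \ref{lem:ift}, the map $a\mapsto u^+=\ell^+(p)(\Phi^+-\Phi^+(p))$ has an inverse on $\D^{m+1}$, with values in $|a|\le R^{O(1)-C_3}$. There $\ell^+$ is within $1$ of $\ell^+(p)$, and $\Phi^+-\Phi^+(p)$ is within $1$ of $\ell^+(p)^tu^+$. So \eqref{eq:chart} holds in rank $m+1$.

Apart from the subvector $\Phi$, the vector $\Theta$ is bounded by $R^{O(1)}$ on $I_2$. This gives the bound on the oscillation.

\smallskip\noindent\emph{Step 6: the new equations.}
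Let $\mathfrak I$ be the ideal spanned by the $u^\alpha t^l$ with $|\alpha|>K$ or $l>K$. We adjoin as unknowns $\sigma$ and the coefficients of two series $Z,\hat B$ modulo $\mathfrak I$. The equations, in which the center $z$ is now a variable, are
\[
F^z(Z;u/8,\sigma t)\equiv0,\qquad E_y(Z)\hat B\equiv I\pmod{\mathfrak I},
\]
together with \eqref{eq:sigma}, which is quadratic in these unknowns. They have degree at most $4$ and coefficients bounded by $2^{O(\Lambda)}$.

We check the Jacobian at each point $q(a)$ of a new chart. The Taylor coefficients of $z$, $B$ and $\partial_uz$ modulo $\mathfrak I$ are bounded by $2^{O(\Lambda)}$ there, by Step 3. For fixed $\sigma$, the Jacobian of the two congruences is block triangular. Its diagonal blocks are multiplication by $F^z_z(Z)$ and by $E_y(Z)$. By Step 1, their inverses are multiplication by polynomials of bounded degree in the series just mentioned. So these inverses are bounded by $2^{O(\Lambda)}$. The Schur complement for the remaining unknown $\sigma$ is the derivative of the left side of \eqref{eq:sigma} in $\sigma$. It is at least $2/\sigma$ at $a=0$, and so has modulus at least $1$ on the new chart.

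We then adjoin, in order: $\Theta$; the first derivatives in $x$ of all the variables so far; $W$, which is $\partial_x\Theta$ times the linear coefficients of the $x$-part of $Z$; the matrix $T$, with the equation $TW^tWT=I$; and finally $\ell^+$ and $\Phi^+$. All the equations have degree at most $4$.

The full Jacobian is block triangular with a bounded number of blocks. The new diagonal blocks are identities, the numbers $1+2^i\sigma$, copies of the preceding Jacobian, and the linearization of the equation for $T$. At $a=0$ this linearization is $\dot T\mapsto\dot TT^{-1}+T^{-1}\dot T$. Its inverse is bounded by $R^{O(1)}$, because $T$ is positive definite, and this persists on the new chart. So the new charts consist of good zeros of a system of height $O(\Lambda)$.

\smallskip\noindent\emph{Step 7: complexity.}
Adjoin $\sigma$ and $T$ to $\zeta$. On the graph of $y$, the operators $\partial/\partial x_i$ are rational vector fields in $(x,\zeta)$ with denominator $\det H_\zeta$. The fields $\partial_{u_i},\partial_t$ are obtained from them by inverting the matrix $\ell(p)\,\partial\Phi/\partial(x_1,\dots,x_m)$. Its inverse is a submatrix of $\partial_uz_p$, so its determinant at $p$ has modulus at least $2^{-O(k\Lambda)}$.

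The $w_{\alpha l}$ arise from at most $2K$ applications of these fixed fields, with $\ell(p)$ treated as a parameter and substituted afterwards. By the quotient rule and Markov's inequality, each application \emph{adds} at most $D\Lambda^{O(1)}$ to the degree parameter and to the logarithm of the norm.

By the formulas in Step 6, the new variables and the entries of the new inverse Jacobian are obtained from these, and from $\sigma$ and $T$, by a bounded number of rounds of the following operations: one differentiation; products of $\Lambda^{O(1)}$ factors; sums of $2^{O(\Lambda)}$ terms over a common denominator; and division by $O(\Lambda)$ quantities of modulus at least $2^{-\Lambda^{O(1)}}$. Append to $H$ the numerators of the equations for $\sigma$ and $T$. The Jacobian in $\zeta$ remains block triangular, and its new diagonal blocks were estimated in Step 6. So the new complexity is $D\Lambda^{O(1)}$.
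\end{proof}

\subsection{Proof of Theorem \ref{thm:embed}}
We first construct a model of rank $0$. Introduce variables for the $T_a(x_i/3)$, $a\le d_i$, using the relations
\[
T_{2a}=2T_a^2-1,\qquad T_{2a+1}=2T_aT_{a+1}-T_1.
\]
Then introduce their products over $i$, one factor at a time. All these variables are bounded by $1$ on $I_3$. The system is triangular of depth $O(k+\log d)$, and each row of its Jacobian has bounded absolute sum. So the entries of the inverse Jacobian are bounded by $2^{O(k+\log d)}$.

A normalized polynomial is a combination of these products with coefficients at most $2^k$. Adjoin each $f_j$ by one quadratic equation, and put $\Phi=2k(10k)^{10}\,((d_ix_i)_i,(f_j)_j)$. This model has height $\Lambda_0=O(k^2+k\log d+\log(s/\eps))$. Its complexity and oscillation are $(s\Lambda_0)^{O(1)}$.

Apply Proposition \ref{prop:step} $k$ times. The resulting model has height $2^{O(k)}\Lambda_0$. Its complexity $D$ and oscillation $\Omega$ are at most $(s\log(d/\eps))^{k^{O(1)}}$. Properties (1) and (2) follow from \eqref{eq:chart}.

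It remains to prove (3). Fix a box with a vertex $x^0$, and put $\xi_i=d_i(x_i-x_i^0)$. By the Bernstein--Walsh inequality, the coefficients of the $A_\nu$ and of $H$ are bounded by $2^{O(kD)}$ for complex $|\xi_i|\le4$. Replace them by their Taylor polynomials in $\xi$ of degree $D^C$, for a large constant $C$. By Lemma \ref{lem:ift}, the truncated system defines a map $\Phi'$ on the box whose $C^1$-distance from $\Phi$, in the coordinates $\xi$, is at most $1/2$. Since $|d\Phi|\ge|d\xi|$, it suffices to bound the volume of $\Phi'$.

For a linear map $\Gamma:\R^M\to\R^k$, B\'ezout's theorem in the $O(k^3)$ variables $(\xi,\zeta)$ shows that each fiber of $\Gamma\Phi'$ has at most $D^{O(k^3)}$ regular points. Choose $\Gamma$ with independent standard Gaussian entries. For each $x$ in the box, both of the following hold with probability at least $1/2$: the vector $\Gamma(\Phi'(x)-\Phi'(x^0))$ has norm at most $2\sqrt k(\Omega+1)$, and the Jacobian of $\Gamma$ on the tangent space is at least $k^{-O(k)}$. Averaging the area formula over $\Gamma$ bounds the volume by $k^{O(k)}(\Omega+1)^kD^{O(k^3)}$. \qed

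\subsection{Deformation of the equations}
We turn to Theorem \ref{thm:main}. Call a quantity \emph{moderate} if it is at most $(s\log(\kappa d))^{k^{O(1)}}$. We replace each $d_i$ by $4kd_i$, which multiplies $N(S)$ by a moderate factor.

Regard $\cQ$ as a map, and put $G=d\cQ^t\,\cQ$ and $\mathsf H=d\cQ^t\,d\cQ$. Let $L=(sk\kappa d)^{O(1)}$ be a bound for $\kappa$, and for the $C^3$-norms of $\cP$, $G$ and $\mathsf H$ on $I_3$. Let $U$ be the set of points of $I_2$ at distance less than $L^{-10}$ from $V$.

For $x\in U$, let $x'$ be a nearest point of $V$. The matrix $\mathsf H(x')$ vanishes on the tangent space and is at least $L^{-2}$ on the normal space. So on $U$ the spectral projector $\Pi$ of $\mathsf H$ for the eigenvalues above $L^{-5}$ is analytic and semi-algebraic, and $\Pi(x)=\Pi(x')+O(L^3|x-x'|)$. Since $G(x)=\mathsf H(x')(x-x')+O(L|x-x'|^2)$, we have
\begin{equation}\label{eq:tube}
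|\Pi G|\ge\tfrac12|G|\ge\tfrac14L^{-2}|x-x'|\qquad\text{on }U.
\end{equation}

Let $\eps=L^{-C}$, with $C$ large. Let $b:I_2\to[0,1]^k$, and $c_P:I_2\to[0,1]$ for $P\in\cP$, be semi-algebraic $C^2$ maps with first derivatives bounded by $L$. Put
\[
\tilde V=\{x\in U:\Pi(G/\eps-b)=0\},\qquad g_P=P/\eps-c_P.
\]
The strata of $\tilde V$ are defined using the signs of the $g_P$.

\begin{lemma}\label{lem:deform}
There is a semi-algebraic homeomorphism, compatible with the strata, from $S$ to a compact union $\tilde S$ of strata of $\tilde V$. The set $\tilde S$ lies within distance $1/(4d)$ of $S$.
\end{lemma}

\begin{proof}
For $t\in[0,1]$, consider $V_t=\{x\in U:\Pi(G-t\eps b)=0\}$ and the functions $P-t\eps c_P$. By \eqref{eq:tube}, $V_0=V\cap I_2$, and each $x\in V_t$ satisfies $|x-x'|\le L^3\eps$.

Near $x$, the set $V_t$ is defined by $\Pi(x')\Pi(G-t\eps b)=0$. The differential of this map is within $L^{O(1)}\eps$ of $\mathsf H(x')$. If $P-t\eps c_P$ vanishes at $x$, then $|P(x')|\le1/\kappa$. By regularity, the differentials of all the vanishing functions are $L^{-O(1)}$-independent.

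A partition of unity now gives a flow of speed $L^{O(1)}\eps$ that follows the strata as $t$ varies. It carries $S$ to a set $\tilde S$ as required. Apply Lemma \ref{lem:isotopy} to the trace of this flow, which is a union of components of semi-algebraic sets.
\end{proof}

Apply Theorem \ref{thm:embed} to the entries of $\mathsf R=\mathsf H(\mathsf H+L^{-5})^{-1}$, and to $1/(1+F^2)$ and $F/(1+F^2)$, where $F$ ranges over the $P/\eps$ and the $G_i/\eps$. After normalization the denominators are at least $L^{-O(k)}$. So each box has moderate volume.

From now on, distances refer to the path metric induced by $\Phi$. In each chart $|du|\le|d\Phi|\le4k|du|$ for $|u_i|\le\frac12$. So, for $\delta\le\frac14$, a $\delta$-separated subset of $I_{3/2}$ has at most a moderate multiple of $\delta^{-k}$ points in each box.

If $|F|\le3\sqrt k$ at one real point of a chart, then $F$ is holomorphic on the chart and varies there by less than $1/10$. Consider a chart, centered at $p\in I_{3/2}$, which meets $\tilde V$. By \eqref{eq:tube}, $G/\eps$ is holomorphic and bounded by $3\sqrt k$ on it, and its real part lies in $U$. The matrix $\mathsf R$ is nearly constant there, with eigenvalues close to $0$ or $1$. So its spectral projector $\Pi$ is holomorphic and nearly constant.

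Let the columns of $\mathsf O$ be an orthonormal basis of the image of $\Pi(p)$. In this chart $\tilde V$ is the zero set of
\[
e=(\mathsf O^t\Pi\mathsf O)^{-1}\mathsf O^t\Pi\,(G/\eps-b).
\]
Adding a constant vector $\mathsf O\beta$ to $b$ subtracts $\beta$ from $e$.

\begin{lemma}\label{lem:trans}
One can choose $b$, the $c_P$, and $\eta>0$ with $1/\eta$ moderate, so that the following holds. At each $x\in\tilde V\cap I_{3/2}$, the differentials of the components of $e$, and of the $g_P$ with $|g_P(x)|\le\eta$, are $\eta$-independent. In the chart at $x$, these functions have $C^2$-norm at most $2^{O(k)}$ on $|u_i|\le\frac12$.
\end{lemma}

\begin{proof}
Take each $b_i$ and each $c_P$ to be a combination of the tensor product cubic B-splines of the grid, with independent coefficients uniform in $[0,1]$. These splines form a $C^2$ partition of unity. The bounds on derivatives follow from Theorem \ref{thm:embed}(2).

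Choose a maximal $\frac14$-separated subset of $I_{3/2}$. Keep those of its points $p$ whose chart contains a point of $U$ with $|G|\le2\sqrt k\eps$. The other charts never meet $\tilde V$. For each such $p$, consider the sets $\mathcal I$ of at most $k+1$ polynomials $P\in\cP$ with $|P(p)|\le2\eps$, and put $h=(e,(g_P)_{P\in\mathcal I})$. The bad event for $(p,\mathcal I)$ is that, at some point of $[-\frac12,\frac12]^k$, we have $|h|\le\eta$ and the components of $dh$ are not $\eta$-independent.

This event involves at most $2k+1$ splines, and at most $5^k$ coefficients of each. For each spline, write these coefficients as their minimum plus non-negative differences. Fix the differences and the position of the minimum. This costs a factor of at most $5^{k(2k+1)}$ in the probability. The minimum then enters the spline as an additive constant. Fix also the component of the constant in $b$ that is orthogonal to $\mathsf O$.

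On each of the at most $2^k$ boxes meeting the chart, $h$ is now a fixed holomorphic map, bounded by $2^{O(k)}$, minus the vector of the remaining constants. By Lemma \ref{lem:sard}, the bad event has probability at most $\eta(\log1/\eta)^{k^{O(1)}}$.

Events centered more than ten boxes apart involve disjoint sets of coefficients. So each event depends on a moderate number of the others, and the local lemma applies with $1/\eta$ moderate. On $\tilde V$, a change of chart multiplies $de$ by a nearly orthogonal matrix. The lemma follows after dividing $\eta$ by $k^{O(1)}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:sing}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:deform} it suffices to triangulate $\tilde S$. Let $\delta>0$ be small, with $1/\delta$ moderate. Choose a maximal $\delta$-separated set of \emph{sites} in $I_{3/2}$, and order it. Given weights $\lambda_q\in[0,1]$, put
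\[
h_q=\delta^{-2}|\Phi-\Phi(q)|^2-\lambda_q.
\]
The \emph{label} of a point of $\tilde V$ consists of the signs of the $g_P$, and of the set of sites which minimize $h_q$ among the sites within distance $10\delta$. At this scale, distances agree with Euclidean distances between images under $\Phi$ to within one percent. So the minimum is at most $1$, and the minimizers lie within $2\delta$.

Fix a site $p$ within $2\delta$ of $\tilde S$. We work in the coordinates $v=u/\delta$ of its chart, on the ball $|v|\le3$. Let $\mathcal N_p$ be the set of sites within $5\delta$ of $p$, so that $\card(\mathcal N_p)\le2^{O(k)}$. Let $\cP_p$ be the set of $P$ for which $g_P$ vanishes somewhere on the ball. By Lemma \ref{lem:trans}, $\card(\cP_p)\le k$.

The functions
\[
e/\delta,\qquad g_P/\delta\ \ (P\in\cP_p),\qquad h_q-h_{q'}\ \ (q,q'\in\mathcal N_p)
\]
have gradients bounded by $2^{O(k)}$. They are $2^{O(k)}\delta$-close in $C^1$ to their affine Taylor polynomials at $v=0$.

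A \emph{list of order $j$} consists of the affine Taylor polynomials of the following functions: all components of $e/\delta$; the $g_P/\delta$ for $P$ in a subset of $\cP_p$; and $h_{q_1}-h_{q_0},\dots,h_{q_j}-h_{q_0}$, where $q_0<\dots<q_j$ lie in $\mathcal N_p$ and $j\le k+1$. Its \emph{wedge} is the norm of the exterior product of the gradients. By Lemma \ref{lem:trans}, lists of order $0$ have wedge at least $\mu_0=(\eta/2^{O(k)})^k$. Put $\gamma=2^{-Ck^2}$ and $\mu_j=\mu_0\gamma^j$.

\smallskip\noindent\emph{Claim.} The weights can be chosen so that each list of order $j$ either has wedge at least $\mu_j$, or has, at every point of the ball, a member of modulus at least $\mu_j$.

\smallskip
We choose the weights in order. Consider a list whose last site is $q$ and whose wedge is less than $\mu_j$. The wedge does not depend on the weights. Let $Z$ be the subset of the ball on which all members but the last have modulus less than $\mu_j$. If $Z$ is empty, there is nothing to prove.

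Otherwise the shorter list has wedge at least $\mu_{j-1}$. So the last gradient is within $\gamma$ of a combination of the others, with coefficients at most $2^{O(k^2)}/\mu_{j-1}$. The last member therefore varies by at most $2^{O(k^2)}\gamma$ on $Z$, and this list excludes an interval of values of $\lambda_q$ of length $2^{O(k^2)}\gamma$. Over all $p$, there are $2^{O(k^2)}$ lists with last site $q$. For $C$ large some value of $\lambda_q$ remains, which proves the claim.

\smallskip
Now take $\delta=2^{-C'k^2}\mu_{k+1}$, with $C'$ large. For each choice of signs, consider the set
\[
\{|v|\le3:\ e=0,\ \ \pm g_P\ge0\ (P\in\cP_p),\ \ h_q-h_p\ge0\ (q\in\mathcal N_p\setminus\{p\})\}.
\]
Deform all the defining functions linearly to their affine Taylor polynomials. The set never meets the sphere $|v|=3$, because some $h_q-h_p$ is less than $-1$ at each point of that sphere. By the claim, the constraints active at any point have independent gradients throughout the deformation. Here we use that the wedge does not depend on which of the tied sites is taken as $q_0$.

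By Lemma \ref{lem:isotopy}, the set is semi-algebraically homeomorphic to a convex polytope, and its parts with constant label correspond to the open faces. Each such part is connected and has constant signs, so it is contained in $\tilde S$ or disjoint from it. Hence the labels decompose $\tilde S$ into a regular semi-algebraic cell complex. Its barycentric subdivision is a triangulation compatible with the strata.

Each site contributes at most $2^k$ polytopes, of dimension at most $k$ and with $2^{O(k)}$ facets. So it contributes $2^{O(k^2)}$ simplices. The sites used lie in at most $3^kN(S)$ boxes, and each box contains a moderate number of sites.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Take $\cQ=\emptyset$, and define the $g_P$ using the given $\eps$. Regularity is then needed only in Lemma \ref{lem:deform}, which we omit. Lemma \ref{lem:trans} and the construction of the cells apply, with $1/\eps$ in place of $\kappa$.

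Since $0\le c_P\le1$, the set defined by the conditions $g_P\le0$ contains $S$ and is contained in $S^\eps$. Let $S'$ be the union of the closures of the open cells that meet $S$. It is a subcomplex of this set, it contains $S$, and it has the required size.
\end{proof}

\section{A few applications}\label{sec:app}

\subsection{Polynomials having two different degrees}
Let $V$ have dimension $k'$ and be defined in degree $d'$, and let $\cP$ have degree $d\ge d'$. Barone and Basu \cite{BB} bounded the number of strata by a multiple of $(d')^{k-k'}d^{k'}$. Conjecture 1 of \cite{BR} predicts the same dependence on the degrees for all Betti numbers. In the regular case this dependence holds for triangulations, up to our polylogarithmic factor.

\begin{corollary}
In Theorem \ref{thm:main}, let $d_1=\dots=d_k=d$. Suppose that $\dim V\le k'$, and that the polynomials in $\cQ$ have total degree at most $d'$, where $1\le d'\le d$. Then $S$ has a triangulation of size at most
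\[
(d')^{k-k'}d^{k'}\,\bigl(s\log(\kappa d)\bigr)^{k^{O(1)}}.
\]
\end{corollary}

\begin{proof}
Translate the grid generically. This changes $N(S)$ by a factor $2^{O(k)}$, and afterwards $V$ misses all faces of codimension greater than $k'$. If a box meets $V$, take a minimal face of it that meets $V$. That face contains a whole component of the intersection of $V$ with its affine span.

There are $2^{O(k)}d^j$ relevant spans of codimension $j$. By \cite{M}, each intersection has at most $(2d')^{k-j}$ components. Summing over $j\le k'$ gives $N(S)\le2^{O(k)}(d')^{k-k'}d^{k'}$.
\end{proof}

\subsection{Sets defined over the integers}
\begin{corollary}
Let $\cQ,\cP$ consist of $s$ integer polynomials of degree at most $d$ and bit size at most $\tau$, where $d\ge2$. Suppose that $V=\mathrm{Zer}(\cQ,\R^k)$ is a manifold with tangent spaces $\ker d\cQ$, and that the members of $\cP$ vanishing at any point of $V$ have independent differentials on $V$. Then every compact $\cP$-semi-algebraic subset $S$ of $V$ has a triangulation of size $(sd\tau)^{k^{O(1)}}$.
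\end{corollary}

\begin{proof}
By quantifier elimination and Cauchy's bound on roots, $S\subset I_r$ with $\log r\le\tau(sd)^{k^{O(1)}}$. Rescale the variables and the polynomials so that $S\subset I_1$ and the polynomials are normalized. By compactness, the pair is $\kappa$-regular for all large $\kappa$.

The normal space of $V$ is the image of $\mathsf H$, and it suffices to test subsets of $\cP$ with at most $k+1$ elements. So $\kappa$-regularity is a universal formula in $O(k)$ variables. The same two tools give a valid $\kappa$ with $\log\kappa\le\tau(sd)^{k^{O(1)}}$. Now apply Theorem \ref{thm:main}.
\end{proof}

The corollary covers real and complex projective varieties whose equations satisfy the Jacobian criterion. Identify projective space with the symmetric or Hermitian matrices $A$ such that $A^2=A$ and $\operatorname{tr}A=1$, and impose the equations on each column of $A$.

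\section{Open problems and future directions}\label{sec:open}
\begin{enumerate}
\item Can $\kappa$ be removed from Theorem \ref{thm:main}? In particular, for fixed $k$, does every compact non-singular hypersurface of degree $d$ in $\R^k$ have a triangulation of size $O(d^k)$?
\item Can the factor $s^{k^{O(1)}}$ be lowered to $s^{\dim V}$, up to logarithms, as in the bounds on Betti numbers?
\end{enumerate}

\end{document}
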